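\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\def\NN{{\mathbb N}}\def\RR{{\mathbb R}}\def\TT{{\mathbb T}}\def\ZZ{{\mathbb Z}}
\def\cB{\mathcal B}\def\cD{\mathcal D}\def\cF{\mathcal F}\def\cH{\mathcal H}
\def\cM{\mathcal M}\def\cN{\mathcal N}\def\cP{\mathcal P}\def\cW{\mathcal W}
\def\id{\mathrm{id}}\def\ve{\varepsilon}\def\p{\partial}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title[Nonuniform hyperbolicity near the identity]{Nonuniformly hyperbolic diffeomorphisms near the identity: the optimal dimension and the case of surfaces}
\author{Claude}
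\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on every compact connected Riemannian manifold of dimension at least three, each $C^\infty$ neighborhood of the identity contains a volume preserving nonuniformly hyperbolic diffeomorphism with any prescribed number $\ell\in\NN\cup\{\infty\}$ of ergodic components, all of them Bernoulli. The bound on the dimension is optimal: on the sphere and the projective plane, with or without holes, no area preserving diffeomorphism near the identity is nonuniformly hyperbolic. This disproves a conjecture of Hu in dimension two. On all other compact surfaces the statement holds for every finite $\ell$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and Main Results}

Throughout, maps are $C^\infty$ and $\cM$ is a compact connected Riemannian manifold, with or without boundary. We write $\|\cdot\|_r$ for the $C^r$ norm, using an embedding of $\cM$ in a Euclidean space.

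A volume preserving diffeomorphism is \emph{nonuniformly hyperbolic} when the set of points with a zero Lyapunov exponent is null. By Pesin \cite{Pesin}, such a map has at most countably many ergodic components. Bernoulli examples were built on all surfaces by Katok \cite{K} and in all higher dimensions by Dolgopyat and Pesin \cite{DP}. Dolgopyat, Hu and Pesin \cite{DHP} gave an example on $\TT^3$ with infinitely many components. These maps are far from the identity.

Hu and Talitskaya \cite{HT} found examples with infinitely many components that are $C^1$ close to the identity, on a particular four-manifold. Hu conjectured that examples with infinitely many components exist near the identity on every compact manifold (see \cite[\S1.1]{CHY}). Chen, Hu and Yang \cite{CHY} proved this in the $C^r$ topology, with any number of components, when $\dim\cM\ge5$.

Two further results bear on low dimensions. Berger and Turaev \cite{BT} constructed area preserving maps of the disk, $C^\infty$ close to the identity, with nonzero exponents on a set of positive area. Berger, Gourmelon and Helfter \cite{BGH} obtained maps of $\TT^2$ near the identity for which some smooth volume form is ergodic and hyperbolic, and also higher dimensional analogues on manifolds with a circle factor. Their volume form comes out of the construction and is not prescribed.

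In this paper we find the exact range of dimensions in which the theorem of \cite{CHY} holds.

\begin{thmx}\label{A}
Suppose $\dim\cM\ge3$. Given $\ve>0$, $r\in\NN$ and $\ell\in\NN\cup\{\infty\}$, there is a diffeomorphism $F$ of $\cM$ such that:
\begin{enumerate}
\item $F$ preserves the Riemannian volume;
\item $F$ is nonuniformly hyperbolic;
\item the number of ergodic components of $F$ is $\ell$, and each is open mod $0$ and Bernoulli;
\item $\|F-\id\|_r<\ve$.
\end{enumerate}
Moreover, any $\ell$ disjoint nonempty connected open sets whose union has full volume can be prescribed as the components.
\end{thmx}

Call a compact surface \emph{spherical} if it is obtained from $S^2$ or $\RR P^2$ by removing finitely many open disks, possibly none.

\begin{thmx}\label{B}
Suppose $\dim\cM=2$.
\begin{enumerate}
\item If $\cM$ is spherical, then every area preserving diffeomorphism in some $C^R$ neighborhood of the identity has zero Lyapunov exponents on a set of positive area. Here $R$ is an absolute constant.
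\item If $\cM$ is not spherical, then for all $\ve>0$, $r\in\NN$ and finite $\ell$ there is a diffeomorphism with properties (1)--(4) of Theorem \ref{A}.
\end{enumerate}
\end{thmx}

Thus Hu's conjecture is true in every dimension at least three, and false for the sphere, the disk and the annulus. For finite $\ell$, the two theorems decide the question for every manifold of dimension at least two. We do not settle the remaining case, namely $\ell=\infty$ on a non-spherical surface.

\subsection{Key Reductions and Strategy of Proof}

Theorem \ref{A} reduces to the construction of one component.

\begin{thmx}\label{C}
Suppose $m=\dim\cM\ge3$, and let $O$ be a nonempty connected open subset of the interior of $\cM$. Given $\ve>0$ and $r\in\NN$, there is a volume preserving diffeomorphism $f$ with $\|f-\id\|_r<\ve$ such that $f-\id$ vanishes to infinite order outside $O$, and $f|O$ is Bernoulli with one positive and $m-1$ negative exponents.
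\end{thmx}

As in \cite{CHY}, which uses the flows of \cite{HPT}, we start from the time-$t$ map of a flow and remove its zero exponents. Our flow is different, and we do not use the results of those papers. We insert a \emph{plug}: a perturbation, small in $C^r$, whose effect on the first return map is of order one. Plugs and their concatenation are modeled on the plugins of \cite{BGH}, but ours preserve the given volume. They are built by conjugation, in the spirit of Anosov and Katok \cite{AK}. The plug shares the stable contraction among the neutral directions, following an idea of Shub and Wilkinson \cite{SW}.

Theorem \ref{B}(1) is a consequence of the following alternative.

\begin{thmx}\label{D}
There is $R\in\NN$ with the following property. On a compact connected oriented surface $S$ of genus zero, every area preserving diffeomorphism $f$ sufficiently $C^R$ close to the identity satisfies at least one of:
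\begin{enumerate}
\item[(I)] for some $n\ge1$, a set of positive area is filled by $f^n$-invariant $C^1$ circles on which $f^n$ is $C^1$ conjugate to irrational rotations;
\item[(II)] $f^{n_i}\to\id$ in the $C^1$ topology for some sequence $n_i\to\infty$.
\end{enumerate}
\end{thmx}

In particular, no such $f$ is topologically mixing. Alternatives between invariant circles and rigidity are known for pseudo-rotations \cite{AFLXZ}, and Herman's last geometric theorem \cite{FK} gives invariant circles under a Diophantine condition. Theorem \ref{D} needs no assumption on periodic points or rotation numbers.

To prove it, we approximate $f$ to high order by a Hamiltonian flow, as in Neishtadt's averaging \cite{N}. If the period of the flow varies, we get (I). Otherwise the flow is almost periodic on the whole surface, an iterate of $f$ is much closer to the identity, and we repeat. On non-spherical surfaces this obstruction is avoided by flowing around a handle.

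\section{Theorem \ref{C} Implies Theorem \ref{A}}

\subsection{Preliminaries from Differential Topology}

We use three standard facts.
\begin{enumerate}
\item[(T1)] A connected $m$-manifold without boundary contains an open set of full measure diffeomorphic to $\RR^m$, namely the complement of a cut locus of a complete metric.
\item[(T2)] On a connected manifold with compact, possibly empty, boundary, take two smooth volumes of equal finite mass which agree near the boundary. Then one is carried to the other by a diffeomorphism that preserves each end and is the identity near the boundary. This is the theorem of Moser and Greene--Shiohama \cite{GS}. Its proof, by compactly supported Moser deformations along an exhaustion, does not use orientability.
\item[(T3)] If $\omega_i$ are forms compactly supported in an open set $O$ and $\delta_i>0$ decrease fast enough, then $\sum\delta_i\omega_i$ converges in $C^\infty(\cM)$ and vanishes to infinite order outside $O$.
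\end{enumerate}
Fact (T3) plays the role of the flatness conditions in \cite{K,CHY}.

\subsection{Proof of Theorem \ref{A}}

Let $O_k$, $k=1,2,\dots$, be $\ell$ disjoint connected open subsets of the interior whose union has full volume. They exist by (T1). Theorem \ref{C} gives maps $f_k$ for $O_k$ with $\|f_k-\id\|_{r+k}<2^{-k}\ve$. Let $F$ equal $f_k$ on $O_k$ and the identity elsewhere. Then $F-\id=\sum_k(f_k-\id)$ converges in $C^\infty$. So $F$ is a smooth volume preserving bijection, hence a diffeomorphism, and it has all the required properties. \qed

\section{Construction and Proof of Theorem \ref{C}}

\subsection{Plugs}

Let $Y$ be a manifold with a smooth volume. Give $\RR\times Y$ the product volume, and put $R_t(\theta,y)=(\theta+t,y)$. If $P$ is a volume preserving diffeomorphism of $\RR\times Y$ commuting with $R_1$, let $P_t$ be its conjugate under $(x,y)\mapsto(\theta,y)=(tx,y)$. Then $P_t$ commutes with $R_t$.

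\begin{definition}
A \emph{$t$-plug for $P$} over an interval $I\subset(0,1)$ is a volume preserving diffeomorphism $F$ of $\RR\times Y$ such that $F=R_t$ outside a compact subset of $I\times Y$, and $F=\Gamma R_t\Gamma^{-1}$ for a diffeomorphism $\Gamma$ with $\Gamma=\id$ for $\theta\ll0$ and $\Gamma=P_t$ for $\theta\gg0$.
\end{definition}

The relation $F\Gamma=\Gamma R_t$ gives $\Gamma=\id$ to the left of $I$, and $\Gamma(z)=P_t(z)$ whenever $P_t(z)$ lies more than $t$ to the right of $I$. Plugs can be \emph{concatenated}. If $F_1,F_2$ are plugs for $P_1,P_2$ over disjoint intervals $I_1<I_2$, then the map equal to $F_i$ over $I_i$ and to $R_t$ elsewhere is a plug for $P_2P_1$, with $\Gamma=\Gamma_2\Gamma_1$.

\begin{lem}\label{plug}
Fix $r\ge1$.
\begin{enumerate}
\item[(a)] Let $\zeta_\sigma$, $0\le\sigma\le1$, be a compactly supported volume preserving isotopy of $Y$ with $\zeta_0=\id$. Then, for small $t$, the map $\id\times\zeta_1$ has a $t$-plug over $I$ with $\|F-\id\|_r=O(t)$.
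\item[(b)] Let $Y'\times\RR/L\ZZ\subset Y$ be an open set with coordinates $(y',s)$ and a product volume. Let $K(y',s)$ be compactly supported in it, and let $h\in\RR$ be a period of $K$ in $s$; we allow $h=0$. Then
\[
P(x,y',s)=(x+v,\,y',\,s-hv),\qquad v=\p_sK(y',s+hx),
\]
has a $t$-plug over $I$ with
\begin{equation}\label{size}
\|F-\id\|_r\le C|I|^{-r-2}\big(|h|+t+t\|K\|_{r+1}\big),
\end{equation}
provided the right side is small. The constant $C$ depends only on $r$ and on a compact subset of $Y'$ over which $K$ is supported.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\chi(\theta)$ pass from $0$ to $1$ in the middle ninth of $I$. For (a), take $\Gamma(\theta,y)=(\theta,\zeta_{\chi(\theta)}y)$.

For (b), let $\xi^\sigma$ be the flow of $\chi_0(y')\p_s$, where $\chi_0$ is a cut-off function equal to $1$ over the support of $K$. Choose $q(\theta)$ supported in the middle two thirds of $I$, with $q(\theta)=\theta$ on the middle third. We may assume that the $k$-th derivatives of $q$ and $\chi$ are $O(|I|^{-k})$. Put
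\[
\Phi(\theta,y)=(\theta,\xi^{hq(\theta)/t}y),\qquad \Phi_0(\theta,y)=(\theta,\xi^{h\theta/t}y).
\]
Let $\Xi$ be the time-one map of $\dot\theta=t\chi\,\p_sK$, $\dot s=-t\chi'K$. Then $\Xi'=\Phi_0^{-1}\Xi\Phi_0$ equals $\id$ to the left of a small neighborhood of the middle ninth, and equals $P_t$ to the right of it. In both regions it commutes with $R_t$.

Take $\Gamma=\Phi\,\Xi'$. Away from that neighborhood,
\[
F(\theta,y)=\Phi R_t\Phi^{-1}(\theta,y)=\big(\theta+t,\ \xi^{h(q(\theta+t)-q(\theta))/t}y\big).
\]
In the middle third $\Phi=\Phi_0$, so there $F=\Xi\circ(\Phi R_t\Phi^{-1})\circ\Xi^{-1}$. The two formulas give \eqref{size}.
\end{proof}

\subsection{The Start-up Flow}\label{startup}

Let $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, with eigenvalues $\lambda^{\pm1}$, $\lambda>1$. Let $(u,s)$ be orthonormal local coordinates on $\TT^2$ along the unstable and stable directions. Put
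\[
Y=(\TT^2\setminus\{0\})\times\TT^{m-3},\qquad g(z,w)=(Az,w+\omega),
\]
where $1$ and the coordinates of $\omega$ are rationally independent. Let $\cN_0$ be the mapping torus of $g$, with suspension field $X_0=\p_\theta$ and invariant volume $\Omega_0$.

The mapping torus of $A$ on $\TT^2\setminus\{0\}$ is the complement of the figure-eight knot in $S^3$ \cite{BZ}. Also, $\RR^3\times\TT^{m-3}$ is an open set of full measure in $\RR^m$, by repeated use of polar coordinates. By (T1), $\cN_0$ is diffeomorphic to an open subset of full measure of $O$.

On the end of $\cN_0$ we use the coordinates $(\theta,a,\phi,w)$, with $\theta\in\TT$ and $0<a<a_0<1$, defined by
\[
(\lambda^\theta u,\lambda^{-\theta}s)=\sqrt{2a}\,(\cos\phi,\sin\phi).
\]
There $\Omega_0=d\theta\,da\,d\phi\,dw$, and $X_0$ is invariant under the dilations of $a$. By Cartan's formula, the closed form $\iota_{X_0}\Omega_0$ equals $d(a\alpha)$ on the end, where $\alpha$ is a form on the torus of the variables $(\theta,\phi,w)$.

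Let $(\cN,\Omega)$ be obtained by lengthening the end. Its radial coordinate, now called $b$, ranges over $(-1,a_0)$, and $\Omega=d\theta\,db\,d\phi\,dw$ there. By (T2) we identify $\cN$, once and for all, with an open subset of full measure of $O$, so that $\Omega$ is a constant multiple of the Riemannian volume.

Take smooth convex nondecreasing functions $\kappa_i(b)$ vanishing exactly for $b\le-1+1/i$, and let $\kappa=\sum\delta_i\kappa_i<1$. By (T3), we can choose the $\delta_i$ so that $d(\kappa\alpha)$ extends smoothly by zero across the frontier of $\cN$ in $\cM$. Let $\chi$ be nondecreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For small $\eta>0$, the function
\[
\kappa_\eta(b)=\big(1-\chi(b/\eta)\big)\,\eta\kappa(b)+\chi(b/\eta)\,b
\]
has positive derivative. So $a=\kappa_\eta(b)$ defines a diffeomorphism $c_\eta:\cN\to\cN_0$, which is the identity away from the end. Define $X_\eta$ by $\iota_{X_\eta}\Omega=c_\eta^*(\iota_{X_0}\Omega_0)$, and let $\varphi^t$ be its flow.

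\begin{lem}\label{flow}
The field $X_\eta$ extends to a smooth divergence free field on $\cM$ that vanishes to infinite order outside $\cN$, with $\|X_\eta\|_r\le C_r\eta^{-r}$. On $\cN$, its flow is the special flow over $g$ with a roof function $\tau=\tau(z)$ bounded away from zero. We have $\tau=1$ for $|z|^2\ge C\eta$, and $|\nabla\tau|\le C|z|^{-7}$. The constants do not depend on $\eta$.
\end{lem}

\begin{proof}
On the end, $\iota_{X_\eta}\Omega=d(\kappa_\eta\alpha)$. This is $\eta\,d(\kappa\alpha)$ for $b\le\eta$, and $\kappa_\eta^{(k)}=O(\eta^{1-k})$ for $k\ge1$. The first assertion follows.

Next, $c_\eta$ carries $X_\eta$ to $X_0/\rho$, where $\rho(a)=1/\kappa_\eta'(b)$. Hence $\tau=\int_0^1\rho\,d\theta$, and $\rho=1$ for $a\ge2\eta$. For $b\le2\eta$ we have $\kappa_\eta'\ge c\kappa_\eta$: on $(-1,\eta]$ this follows from convexity, and on $[\eta,2\eta]$ from $\kappa'_\eta\ge c\eta$. Also $|\kappa_\eta''|\le C/\eta\le C/\kappa_\eta$ there. Therefore $|\rho'|=|\kappa_\eta''|/(\kappa_\eta')^3\le Ca^{-4}$. Finally, $a$ is comparable to $|z|^2$.
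\end{proof}

\subsection{A Perturbation that Spreads the Contraction}

Put $d=m-2$. Write $x_1=x$ for the coordinate on the first factor of $\RR\times Y$, and $(x_2,\dots,x_d)=w$. Let $\cF$ be the foliation $\{du=0\}$ of $\RR\times Y$. Fix a point $p$ of period two of $A$, and a small $\gamma>0$.

Cover all of $\TT^2$, except for area $\gamma$, by disjoint squares $Q$ of a small side $\delta$ with sides parallel to the axes. Each $Q$ is a straight piece of an annulus of diameter $O(\delta)$. This annulus has area preserving coordinates $(u,s)\in(-\delta,\delta)\times\RR/L\ZZ$ which extend the linear coordinates centered at $Q$. We take the annuli to be translates of one another; they may overlap. We use only squares so far from $0$, $p$ and $Ap$ that the annuli avoid a neighborhood of $0$ and the boxes $\{|u|,|s|\le\delta_0\}$ centered at $p$ and $Ap$, for some $\delta_0>0$.

Let $\chi:\RR\to[0,1]$ be compactly supported in $(-\delta/2,\delta/2)$, and equal to $1$ on all of this interval except for length $\gamma\delta$. Let $K_0$ be $1$-periodic, with $|K_0'|\le1$ and $|K_0''|\le C/\gamma$, and with $K_0''=1$ outside an interval of length $\gamma$ in each period. For small $h$ with $L/h\in\NN$ and for $1\le j\le d$, define maps over the annulus of $Q$ by
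\begin{align*}
S_j&:\ x_j\mapsto x_j+\p_s\big(h\chi(u)\chi(s)K_0(s/h)\big),\\
T_j&:\ (x_j,s)\mapsto(x_j+v,\ s-hv),\qquad v=\chi(u)K_0'(s/h+x_j).
\end{align*}
The other coordinates are unchanged, and the maps are the identity elsewhere. Let $P$ be the product, over all $Q$ and $j$, of the maps $S_j\,T_j^{-1}S_jT_j\,S_j$. On the leaves of $\cF$ we use the coordinates $(x_1,\dots,x_d,\sigma)$ with $\sigma=s/h$. Put $B=\mathrm{diag}(1,\dots,1,\lambda^{-1})$.

\begin{lem}\label{P}
If $\gamma$ is small enough, the following hold for all small $h$.
\begin{enumerate}
\item $P$ is the identity outside the squares. It preserves each leaf of $\cF$ and changes $s$ by at most $2dh$.
\item For small $t$, the map $P$ has a $t$-plug $F$ over $(\frac14,\frac34)$ which equals $R_t$ outside the annuli. It satisfies $\limsup_{t\to0}\|F-\id\|_r\le Ch$, with $C$ independent of $h$.
\item For a Euclidean norm depending only on $m$, we have $\int_{\TT\times Y}\log\|B\cdot DP|T\cF\|<0$.
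\end{enumerate}
\end{lem}

\begin{proof}
(1) The map $T_j$ changes $s$ by at most $h$. So for small $h$, both $S_j$ and $T_j^{-1}S_jT_j$ are supported over $Q$, where the coordinate $u$ of the annulus is the linear one. Both maps preserve it.

(2) For $j\ge2$ the factors are covered by Lemma \ref{plug}(a). The factors $S_1$ and $T_1^{\pm1}$ are covered by Lemma \ref{plug}(b), with periods $0$ and $h$ respectively. The number of factors does not depend on $h$, and we concatenate their plugs.

(3) Where the cut-off functions and $K_0''$ equal $1$, the derivatives in the $(x_j,\sigma)$-plane are
\[
DS_j=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad DT_j=\begin{pmatrix}2&1\\-1&0\end{pmatrix},\qquad
D(S_jT_j^{-1}S_jT_jS_j)=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]
All factors preserve volume. So outside a set of measure $C\gamma$, the matrix $DP|T\cF$ is the product $J$ of these $d$ quarter turns. Everywhere its norm is at most $(C/\gamma)^{5d}$. Here $C$ depends only on $m$ once $h$ is small.

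The matrix $J$ permutes the $d+1$ axes cyclically, up to sign. Hence $\|BJ\|=\lambda^{-1/(d+1)}$ for a suitably weighted Euclidean norm. The integral is then at most $-\frac{\log\lambda}{d+1}+C\gamma\log(1/\gamma)$, which is negative for small $\gamma$.
\end{proof}

\subsection{The Diffeomorphism and Its Exponents}

Fix $h$ so small that Lemma \ref{P}(2) makes the plug as small as required, and that $2dh<(\lambda-1)\delta_0$. Then take $\eta$ small, and $t\in[\eta^{r+1},2\eta^{r+1}]$ such that $1$, $1/t$ and the coordinates of $\omega$ are rationally independent.

For small $\eta$, the flow box of $\cN$ of height one over the annuli does not depend on $\eta$, and $X_\eta=\p_\theta$ in it. Let $f$ equal the plug $F$ in this box and $\varphi^t$ elsewhere. By Lemmas \ref{flow} and \ref{P}, $f$ is a volume preserving diffeomorphism with $\|f-\id\|_r<\ve$, and $f-\id$ vanishes to infinite order outside $\cN$.

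Define $\pi:\RR\times Y\to\cN$ by $\pi(x+n,y)=f^n(\varphi^{tx}y)$ for $0\le x<1$ and $n\in\ZZ$. This is a local diffeomorphism, it preserves volume up to a constant factor, and $\pi R_1=f\pi$. Put
\[
G=D\circ P,\qquad D(x,y)=\big(x-\tau(y)/t,\ g(y)\big).
\]
Between two visits to the section, $\pi(x,y)$ is the point with flow coordinates $\Gamma(tx,y)$, and $\Gamma=P_t$ beyond the plug. Hence $\pi G=\pi$, and $\pi$ identifies $\cN$ with the quotient of $\RR\times Y$ by $G$.

The map $G$ acts on $Z_j=(\RR/j\ZZ)\times Y$ for each $j\in\NN$, and preserves a finite volume there. On $Z_1$ it is the first return map of $f$ to $\pi([0,1)\times Y)$. We have $G^*du=\lambda\,du$. So $\cF$ descends to an $f$-invariant foliation of $\cN$, and $G$ multiplies the volume on the leaves by $\lambda^{-1}$.

\begin{prop}\label{exp}
At almost every point of $\cN$, the exponent of $f$ on $T\cN/T\cF$ is positive. If $\eta$ is small, all exponents along $\cF$ are negative on a set of positive volume. At almost every point of that set, the local stable manifold is an open piece of the leaf.
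\end{prop}

\begin{proof}
Along $\cF$, the derivative $DG$ is $B\cdot DP$ followed by a shear of norm at most $1+C|\nabla\tau|/t$. By Lemma \ref{flow}, $\log^+\|DG^{\pm1}\|$ is integrable, and
\[
\int\log\big(1+C|\nabla\tau|/t\big)\le C\eta\log(1/\eta)\longrightarrow0\qquad(\eta\to0).
\]
By Lemma \ref{P}(3) and subadditivity, the top exponent of $G$ along $\cF$ has negative integral for small $\eta$. The transverse exponent of $G$ is $\log\lambda$.

Almost every $G$-orbit returns infinitely often to a compact subset of $Z_1$, and on such a set $D\pi^{\pm1}$ is bounded. The return time of $f$ is integrable. So the exponents of $f$ are those of $G$ times a positive factor.

A vector tangent to a local stable manifold is contracted along these returns, while its component $du$ is multiplied by $\lambda$ at each application of $G$. It is therefore tangent to $\cF$. The last assertion follows by comparing dimensions.
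\end{proof}

\subsection{Proof of Theorem \ref{C}}

We use the following facts of Pesin theory \cite{Pesin,PS,BP}. If $\cM$ has a boundary, we apply them on its double.
\begin{enumerate}
\item[(P1)] An invariant set of positive volume with nonzero exponents contains a set $E$ of positive volume such that, for some $j\ge1$, the sets $E,\dots,f^{j-1}E$ are disjoint, $f^jE=E$, and $f^j|E$ is Bernoulli.
\item[(P2)] The basin of $E$ is the set of points whose forward $f^j$-orbit equidistributes for the normalized volume on $E$. It equals $E$ mod $0$ and is a union of stable manifolds. For almost every point outside the basin that has a positive exponent, almost every point of its local unstable manifold is outside the basin.
\end{enumerate}
Choose $E$ inside the set given by Proposition \ref{exp}. We show that $E$ has full volume in $\cN$. Then $j=1$, and the theorem follows. Let $\cB\subset Z_j$ be the preimage under $\pi$ of the basin of $E$. It is $G$-invariant. We use the coordinates $(u,s)$ centered at $p$.

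\smallskip
\emph{Step 1. There are a non-null set $U\subset(-\delta_0,\delta_0)$ and an open ball $\cD$ in the variables $(s,x,w)$, meeting $\{s=0\}$, such that $U\times\cD\subset\cB$.}

Choose $\varrho>0$ and a set $\Lambda$ of positive volume such that $\cB$ contains the leafwise $\varrho$-ball around each point of $\Lambda$. For almost every $\zeta\in\Lambda$, we have $G^k\zeta\in\Lambda$ for infinitely many $k>0$. Pulling back the ball at $G^k\zeta$ gives a connected open subset of the leaf of $\zeta$ which lies in $\cB$ and has volume proportional to $\lambda^k$.

A typical leaf is the product of a stable line of $A$ and a $d$-torus. So this subset projects onto a segment of the line whose length tends to infinity with $k$. Every sufficiently long stable segment crosses $\{s=0,\ |u|<\delta_0\}$. Thus the leaf of $\zeta$ contains a point over this transversal which is interior to $\cB$ within the leaf. The corresponding values of $u$ form a non-null set, because the leaves through a null set of values form a null set. Taking $\cD$ from a countable base proves the claim.

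\smallskip
\emph{Step 2. The complement of $\cB$ is null.}

Suppose it is not. Since the transverse exponent is positive, unstable manifolds are not tangent to $\cF$. By (P2) and Fubini's theorem, there is a $C^1$ curve $\cW$ transverse to $\cF$ of which almost every point is outside $\cB$. The images of $\cW$ under $G$ have the same two properties.

The stable line of $p$ is dense, so $\cW$ crosses the leaf over it. Let $s_k$ be the coordinate of the $k$-th image of the crossing point, measured from $A^kp$. Then $|s_{k+1}|\le(|s_k|+2dh)/\lambda$, so eventually $|s_k|<\delta_0$. After replacing $\cW$ by an image, we may assume that it contains a graph $u\mapsto(u,s(u),\zeta(u))$ defined near $u=0$, with $|s(0)|<\delta_0$. Here $\zeta=(x,w)$.

Over the boxes at $p$ and $Ap$ we have $P=\id$ and $\tau=1$. So for large $k$, the curve $G^{2k}\cW$ contains the graph
\[
u\mapsto\big(u,\ \lambda^{-2k}s(\lambda^{-2k}u),\ \zeta(\lambda^{-2k}u)+k(-2/t,2\omega)\big),\qquad |u|<\delta_0 .
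\]
The translation by $(-2/t,2\omega)$ is minimal on $(\RR/j\ZZ)\times\TT^{m-3}$. Hence, for suitable large $k$, this whole graph lies in $(-\delta_0,\delta_0)\times\cD$. Its points with $u\in U$ belong to $\cB$, which contradicts the choice of $\cW$. \qed

\section{Proof of Theorem \ref{D}}

\subsection{The Inductive Step}

\begin{prop}\label{step}
There are absolute constants $K\ge2$, $A$ and $R>A+1$ with the following property. Let $g$ be an area preserving diffeomorphism of $S$ for which (I) fails. If $\ve=\|g-\id\|_0$ is positive and small enough, and $\|g-\id\|_R\le\ve^{-A}$, then for some $n\ge1$,
\[
\|g^n-\id\|_0\le\ve^K,\qquad\|g^n-\id\|_R\le\ve^{-KA}.
\]
\end{prop}

This implies Theorem \ref{D}. Indeed, suppose that (I) fails for $f$, and hence for its iterates. We may assume that $f$ is not periodic. The hypotheses of the proposition hold for $f$, and they pass from $g$ to $g^n$. We obtain iterates $f^{n_i}$, with $n_i\to\infty$, such that $\ve_i=\|f^{n_i}-\id\|_0\to0$. By interpolation, $\|f^{n_i}-\id\|_1=O(\ve_i^{1-(A+1)/R})\to0$.

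To prove the proposition, we choose integers $K\ll K_1\ll K_2\ll A\ll R$ in this order, with $R\ge6A^2$, and put
\[
\lambda=\ve^{-3A/R}.
\]
In this section, exponents denoted by $C$ are \emph{absolute}: they may change from line to line, but depend neither on $S$ nor on these five integers. The sign $\lesssim$ hides a factor that may depend on all of them, but not on $g$. For small $\ve$ such a factor is less than $\lambda$. We also have $\lambda^C\le\ve^{-1/10}$.

We use three elementary estimates. In the last two, $\Lambda\ge1$.
\begin{enumerate}
\item[(E1)] If $\|v\|_0\le\delta$ with $\delta\ge\ve^A$, and $\|v\|_R\le\ve^{-2A}$, then $\|v\|_j\lesssim\delta\lambda^j$ for $j\le R$. This is interpolation.
\item[(E2)] If $\|e_i-\id\|_j\le\delta\Lambda^j$ for $j\le R+1$ and $n\delta\Lambda\le1$, then $\|e_n\cdots e_1-\id\|_j\lesssim n\delta\Lambda^j$. The same holds with $R+1$ replaced by a smaller order. To see this, rescale the metric by $\Lambda$.
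\item[(E3)] Let $\psi^t$ be the flow of a field $Z$ with $\|Z\|_k\lesssim\Lambda^k$ for $1\le k\le j$. Suppose that $\|D\psi^t\|\le\Lambda$ along an orbit for $|t|\le T$, where $T\le\Lambda$. Then $\|D^j\psi^t\|\lesssim\Lambda^{5j-4}$ there. This follows by induction from the variational equations, since a term containing $D^kZ$, $k\ge2$, contributes $\Lambda^{2+k}\Lambda^{5j-4k}$.
\end{enumerate}

\subsection{Approximation by a Flow}

Choose a metric with the given area form which is a product near $\p S$. Because $S$ has genus zero, every divergence free field tangent to $\p S$ has a Hamiltonian, which is locally constant on $\p S$.

\begin{lem}\label{avg}
There is such a Hamiltonian $H$, with field $Z$ and flow $\psi^t$, for which $\|Z\|_j\lesssim\lambda^{j+1}$ for $j\le3R$, $\osc H\gtrsim\lambda^{-2}$, and $e=\psi^{-\ve}g$ satisfies $\|e-\id\|_j\lesssim\ve^A\lambda^j$ for $j\le R$.
\end{lem}

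\begin{proof}
For an area preserving $e$ near the identity, the field $V(e)(z)=\exp_z^{-1}e(z)$ is tangent to $\p S$, and $\Div V=O(\|V\|_1^2)$. Let $\Pi$ be the Helmholtz projection onto divergence free fields tangent to $\p S$. Elliptic estimates for the Neumann problem give $\|\Pi V\|_j\lesssim\|V\|_{j+1}$ and $\|V-\Pi V\|_0\lesssim\|V\|_1^2$.

On these divergence free fields there is a smoothing operator $J$ with
\[
\|JX\|_k\lesssim\lambda^{k-j}\|X\|_j,\qquad\|X-JX\|_0\lesssim\lambda^{-k}\|X\|_k\qquad(j\le k\le3R).
\]
To construct it, extend the Hamiltonian beyond $\p S$ and mollify it at scale $1/\lambda$ with a kernel of high order. Then subtract the error on $\p S$, multiplied by a cut-off function of width $1/\lambda$.

Let $\phi_X$ denote the time-one map of $X$. Define
\[
X_0=0,\qquad e_i=\phi_{X_i}^{-1}g,\qquad X_{i+1}=X_i+J\Pi V(e_i).
\]
We claim that for $i\le2A-2$,
\[
\|e_i-\id\|_0\le\ve^{1+i/2},\qquad\|X_i\|_R+\|e_i-\id\|_R\lesssim\ve^{-A}\lambda^i,\qquad\|X_i\|_j\lesssim\ve\lambda^{j+1}\quad(j\le3R).
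\]
Assume this for $i$, and put $W=J\Pi V(e_i)$. By (E1), $\|V(e_i)\|_1\lesssim\ve^{1+i/2}\lambda$. Hence $\|W\|_j\lesssim\ve^{1+i/2}\lambda^{j+1}$. Also $\|W\|_R\lesssim\lambda\|e_i-\id\|_R$. Together with the usual tame estimates for flows and compositions of $C^1$-small maps, these give the last two bounds for $i+1$.

Moreover, $\phi_{X_i+W}$ and $\phi_{X_i}\phi_W$ differ by $O(\|X_i\|_1\|W\|_1)$. Therefore
\[
\|e_{i+1}-\id\|_0\lesssim\ve^{2+i/2}\lambda^4+\lambda^{1-R}\|e_i-\id\|_R\lesssim\ve^{2+i/2}\lambda^4+\ve^{2A-1},
\]
which proves the claim.

Take $Z=X_{2A-2}/\ve$ and apply (E1). Since $\|g-\id\|_0=\ve$, we have $\|Z\|_0\gtrsim1$. With $\|Z\|_1\lesssim\lambda^2$, this gives $\osc H\gtrsim\lambda^{-2}$.
\end{proof}

We extend $H$, with the same bounds, to a closed surface containing $S$.

\subsection{Closed Orbits and Twist}

We need the following form of the twist theorem \cite{Moser,Laz,Po}.

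\begin{thm}\label{KAM}
There are $k_0\in\NN$ and $\delta_*>0$ with the following property. Suppose that an exact area preserving embedding $\TT\times[-1,1]\to\TT\times\RR$ is $\delta_*$-close in $C^{k_0}$ to $(\vartheta,y)\mapsto(\vartheta+\alpha\pm y,y)$ for some $\alpha$. Then a set of positive area is filled by invariant $C^1$ circles on which it is $C^1$ conjugate to irrational rotations.
\end{thm}

A nonconstant closed orbit belongs to a family $\gamma_c\subset\{H=c\}$. We write $T(c)$ for the period, and $T',T''$ for its derivatives.

\begin{lem}\label{orbits}
Let $L$ be large with $\|H\|_{k_0+10}\le L$. Let $\cP$ be the set of zeros of $Z$ at which $|\det DZ|\ge\frac12L^{-2}$. Let $\gamma$ be a nonconstant closed orbit of period at most $L$.
\begin{enumerate}
\item Suppose $|Z|\ge1/L$ on $\gamma$. Then the $L^{-C}$-neighborhood of $\gamma$ lies in an annulus of closed orbits with action-angle coordinates. These coordinates, their inverse and $T^{\pm1}$ are bounded by $L^C$ in $C^{k_0+3}$, and $\|D\psi^t\|\le L^C$ there for $|t|\le L$.
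\item The set $\cP$ has at most $L^C$ points. If $z\in\gamma$ and $|Z(z)|\le L^{-12}$, then $z$ is within $L^4|Z(z)|$ of $\cP$.
\item Each center $p\in\cP$ lies in an invariant disk $D_p$ of diameter at most $L^{-10}$, which contains the $L^{-C}$-ball around $p$. On $D_p$ we have $\|D\psi^t\|\le L^3$ for $|t|\le L$.
\item If $\gamma$ lies in no $D_p$ and $|T''|\le1$ at $\gamma$, then $|Z|\ge L^{-C}$ on $\gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $Y=\nabla H/|\nabla H|^2$. For time $L^{-C}$, the flow of $Y$ carries $\gamma$ to nearby closed orbits on which $|Z|\ge1/(2L)$. For any function $v$,
\begin{equation}\label{div}
\frac{d}{dc}\oint_{\gamma_c}v\,dt=\oint_{\gamma_c}\Div(vY)\,dt .
\end{equation}
This bounds the derivatives of $T$. Every period is $\gtrsim1/\|Z\|_1$. Since $[Z,Y]=(\Div Y)Z$, the matrix of $D\psi^t$ in the frame $(Z,Y)$ is unipotent, with off-diagonal entry $\pm\int_0^t\Div Y$. This bounds $D\psi^t$, and (E3) bounds the higher derivatives. As angle we take the time from an orbit of $Y$, divided by $T$. As action we take $\int T\,dc$.

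(2) The proof of the Morse lemma gives a chart of size $L^{-C}$ around each $p\in\cP$ in which $H-H(p)$ is $xy$ or $\pm(x^2+y^2)$. The chart and its inverse are bounded by $L^C$ in $C^4$. In particular, the points of $\cP$ are $L^{-C}$-separated.

Work in a Darboux chart at $z$, and put $B=DZ(z)$ and $v=Z(z)$. Suppose $|\det B|\le L^{-2}$. As $B$ is traceless, its eigenvalues have modulus at most $1/L$, and $\|e^{tB}\|\lesssim L^2$ for $|t|\le L$. The matrix $N=T^{-1}\int_0^Te^{tB}dt$ has eigenvalues $(e^\mu-1)/\mu$ with $|\mu|\le1$, so $\|N^{-1}\|\lesssim L^2$.

Put $x(t)=\psi^tz-z$. Then $\dot x=v+Bx+O(L|x|^2)$. Variation of constants and a continuity argument give $|x(t)|\lesssim L^3|v|$ on $[0,T]$, and then
\[
0=x(T)/T=Nv+O(L^9|v|^2).
\]
Hence $|v|\gtrsim L^{-11}$, a contradiction. So $|\det B|>L^{-2}$ and $\|B^{-1}\|\lesssim L^3$. Newton's method now gives a point of $\cP$ at distance $\lesssim L^3|v|$ from $z$.

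(3) Take for $D_p$ a small round disk in the Morse chart. With $B=DZ(p)$, we have $\|e^{tB}\|\lesssim L^2$ for $|t|\le L$, and $\|DZ-B\|\lesssim L^{-9}$ on $D_p$. Gronwall's inequality gives the bound.

(4) For each saddle $p\in\cP$, take a cut-off function $\chi_p$ supported in its Morse chart and equal to $1$ on an $L^{-C}$-ball. We take the supports disjoint and $\|\chi_p\|_3\le L^C$. By (2), $|Z|\ge L^{-C}$ on the part of $\gamma$ in the support of $1-\sum\chi_p$. By \eqref{div}, the second derivative of $\oint(1-\sum\chi_p)\,dt$ is $O(L^C)$.

The rest of $T$ is a sum of at most $L^C$ terms, one for each branch of a hyperbola $xy=c$ contained in $\gamma$. After reflections, such a term is
\[
I(c)=\int_0^\infty v(x,c/x)\,\frac{dx}{x},\qquad c>0.
\]
Here $v$ is $\chi_p$ times the density of the area, so $v(0,0)\ge L^{-C}$ and $\|v\|_3\le L^C$. Differentiating twice and substituting $y=c/x$, we get
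\[
c^2I''(c)=\int_0^\infty y\,v_{yy}(c/y,y)\,dy=\int_0^\infty y\,v_{yy}(0,y)\,dy+O(L^Cc)=v(0,0)+O(L^Cc).
\]
Thus every term satisfies $I''\ge L^{-C}c^{-2}-L^Cc^{-1}\ge-L^C$.

If $\min_\gamma|Z|$ is smaller than a sufficiently large negative power of $L$, then by (2) one of the terms has $c\le L^C\min_\gamma|Z|$. This term dominates, and $T''>1$.
\end{proof}

\begin{lem}\label{notwist}
Put $L=\ve^{-K_2}$. Let $\gamma\subset S$ be a closed orbit of period at most $L$, on which $|Z|$ and the distance to $\p S$ are at least $1/L$. Then $|T'|<1/L$ at $\gamma$.
\end{lem}

\begin{proof}
Suppose not. Take the coordinates $(\vartheta,I)$ of Lemma \ref{orbits}(1), with $\gamma=\{I=0\}$. The frequency $\nu(I)=1/T$ satisfies $|\nu'(0)|\ge L^{-4}$. Put $I=\varrho y$, where $\varrho=L^{-C}$ for a large absolute $C$, and let $n=\lceil1/(\ve\varrho|\nu'(0)|)\rceil$.

On $\{|y|\le2\}$, the map $\psi^{n\ve}$ is $\delta_*/2$-close in $C^{k_0}$ to $(\vartheta+\alpha\pm y,y)$ for some $\alpha$. The maps $\psi^{i\ve}$ with $|i|\le n$ are shears with bounded derivatives. We have
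\begin{equation}\label{tele}
g^n=\psi^{n\ve}\circ e^{(n-1)}\cdots e^{(0)},\qquad e^{(i)}=\psi^{-i\ve}e\,\psi^{i\ve}.
\end{equation}
In the coordinates $(\vartheta,y)$, each $e^{(i)}$ is $\ve^{A-1}L^C$-close to the identity in $C^{k_0}$, and $n\le L^C/\ve$. Since $A\gg K_2$, the map $g^n$ is $\delta_*$-close to the standard twist on $\{|y|\le1\}$. It is exact, because $\gamma$ separates $S$ and $g$ preserves area. Theorem \ref{KAM} then gives (I), contrary to our assumption.
\end{proof}

\subsection{Absence of Twist Forces Periodicity}

\begin{lem}\label{periodic}
There is $T_0\in[\lambda^{-C},\lambda^C]$ such that $\|\psi^{T_0}-\id\|_0\le\ve^{K_1}\lambda^C$, and $\|D\psi^t\|\le\lambda^C$ on $S$ for $|t|\le T_0$.
\end{lem}

\begin{proof}
Take $L=\lambda^C$ so large that Lemma \ref{orbits} applies and $\osc H\ge8\,\mathrm{area}(S)/L$. By the coarea formula, the regular values whose level set has total period at most $L/2$ fill at least half of the interval $H(S)$. Choose one at distance at least $L^{-C}$ from $H(\cP)\cup H(\p S)$. By Lemma \ref{orbits}(2), we obtain a closed orbit $\gamma_0$ of period $T_0\le L/2$, on which $|Z|$ and the distance to $\p S$ are at least $L^{-C}$.

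Put $\delta=\ve^{K_1}$. Continue $\gamma_0$ in both directions, as a family of closed orbits, for as long as
\[
T<L,\qquad\min|Z|>\delta,\qquad\mathrm{dist}(\,\cdot\,,\p S)>\delta .
\]
By Lemma \ref{orbits}(1), applied with $1/\delta$ in place of $L$, the family sweeps out an annulus bounded by two closed orbits $\gamma_\pm$. At each of them one of the inequalities becomes an equality.

Lemma \ref{notwist} applies to all orbits within $\delta^C$ of this annulus, so $|T'|\le\ve^{K_2}$ for them. Also $|T'''|\le\delta^{-C}$. Since $K_2\gg K_1$, interpolation gives $|T''|\le1$ on the annulus. Moreover $|T-T_0|\le2L\ve^{K_2}$, so $T$ never reaches $L$. By Lemma \ref{orbits}(4), each orbit of the family either lies in some $D_p$ or satisfies $|Z|\ge L^{-C}$.

Suppose that $\gamma_+\subset D_p$. A component of $\p S$ is a connected subset of a level of $H$ and has diameter of order one. It therefore stays at distance $L^{-C}$ from $D_p$. So $\min|Z|=\delta$ on $\gamma_+$, and $\gamma_+$ bounds a disk of diameter at most $\delta L^C$.

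Otherwise $|Z|\ge L^{-C}$ on $\gamma_+$, and so $\gamma_+$ comes within $\delta$ of $\p S$. By Lemma \ref{orbits}(1), a component of $\p S$ is then one of the neighboring closed orbits. Together with $\gamma_+$ it bounds an annulus of width at most $\delta L^C$.

The same holds for $\gamma_-$. The two caps are too thin to contain $\gamma_0$, so they are attached to the outside of our annulus. The union of the three pieces is open and closed in $S$, hence equal to $S$.

Parts (1) and (3) of Lemma \ref{orbits} now bound $D\psi^t$ everywhere. The map $\psi^{T_0}$ moves points of the annulus by at most $L^C\ve^{K_2}$, and every point of $S$ is within $\delta L^C$ of the annulus. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
By Lemma \ref{periodic} and (E3), $\|\psi^t\|_j\lesssim\lambda^{Cj}$ for $|t|\le T_0$ and $1\le j\le2R+2$. Interpolation gives
\[
\|\psi^{T_0}-\id\|_j\lesssim\ve^{K_1/3}\lambda^{Cj}\qquad(j\le R+1).
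\]
Since $K_1\gg K$, (E2) extends the bound $\|\psi^t\|_j\lesssim\lambda^{Cj}$ to all $|t|\le\ve^{-2K}$, for $1\le j\le R+1$.

By Dirichlet's theorem, there is a positive integer $n\le\ve^{-2K}$ such that $n\ve$ is within $T_0\ve^{2K}$ of $T_0\ZZ$. Then $\|\psi^{n\ve}-\id\|_0\le\ve^{2K}\lambda^C$.

In \eqref{tele}, Lemma \ref{avg} gives $\|e^{(i)}-\id\|_j\lesssim\ve^A\lambda^{C(j+1)}$ for $j\le R$. By (E2), the product of the $e^{(i)}$ differs from the identity by $\lesssim\ve^{A/2}\lambda^{Cj}$ in $C^j$. Consequently
\[
\|g^n-\id\|_0\le\ve^K,\qquad\|g^n-\id\|_R\le\lambda^{C_*R}=\ve^{-3C_*A},
\]
where $C_*\ge1$ is absolute. In particular $C_*$ does not depend on $K$, so we may choose $K\ge3C_*$ at the outset.
\end{proof}

\section{Proof of Theorem \ref{B}}

\subsection{Spherical Surfaces}

If $\cM$ is spherical, then $\cM$ or its orientation cover is an oriented surface of genus zero. We apply Theorem \ref{D} to the map, or to its lift near the identity. In case (I), the exponent along each invariant circle is zero, and by preservation of area so is the other one. In case (II), all exponents vanish. This proves part (1).

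\subsection{Plugs on the Torus}

In the rest of the paper $Y=\TT$, with coordinate $s$. A Hamiltonian diffeomorphism of $\TT^2$ is lifted to $\RR\times\TT$ along its isotopy. The next proof follows the pattern of approximation by shears, as in Turaev \cite{Tur}, followed by insertion of the error, as in \cite{BGH}. Here the rate of approximation is essential.

\begin{lem}\label{torusplug}
Let $P'$ be a Hamiltonian diffeomorphism of $\TT^2$, and let $r\ge1$. For every small $t$ there are a map $\Delta(x,s)=(x+Qs,s)$, with $Q\in\NN$, and a $t$-plug $F$ for $\Delta^{-1}P'\Delta$ over $(\frac14,\frac12)$, such that $\|F-\id\|_r\to0$ as $t\to0$.
\end{lem}

\begin{proof}
An \emph{$n$-wave} is the time-one map of a Hamiltonian $c\cos(2\pi(kx+ls)+\phi)$ with $|c|\le1$ and $0<\max(|k|,|l|)\le n$. Below, $O(\cdot)$ refers to every $C^j$ norm, with constants independent of $n$. We claim that for each $p$ and all large $n$,
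\begin{equation}\label{approx}
P'=W\circ E,\qquad E=\id+O(n^{-p}),
\end{equation}
where $W$ is a product of at most $C_pn^3$ $n$-waves and $E$ is Hamiltonian.

Let $E=\id+O(n^{-q})$ be Hamiltonian, with $q\ge1$. Its generating function $K$ is periodic \cite{MS} and is $O(n^{-q})$, and $E=\id+X_K+O(n^{-2q})$, where $X_K$ is the Hamiltonian field of $K$. The norms of the Fourier terms of $K$ have sum $O(n^{-q})$, and the terms of order greater than $n$ contribute $O(n^{-q-1})$. So the product $W$ of the waves given by the remaining terms satisfies $W^{-1}E=\id+O(n^{-q-1})$.

Now cut the isotopy of $P'$ into $n$ pieces, each $\id+O(1/n)$, and apply this step $p$ times to each piece. The pieces take the form $W_iE_i$, with $E_i=\id+O(n^{-p-1})$. The partial products of the $W_i$ are bounded in every $C^j$. Moving all the $E_i$ to the right therefore gives \eqref{approx}.

Put $Q=n^{3r+7}$. After conjugation by $\Delta$, a wave has the Hamiltonian $K_1(s+hx)$, where
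\[
K_1(s)=c\cos\big(2\pi(l+Qk)s+\phi\big),\qquad h=\frac{k}{l+Qk},\qquad|h|\le\frac2Q .
\]
The number $h$ is a period of $K_1$, so Lemma \ref{plug}(b) applies. We give each wave its own interval, of length comparable to $n^{-3}$. By \eqref{size}, the plugs have size $O\big(n^{3r+6}(Q^{-1}+t(nQ)^{r+1})\big)$. This tends to zero if $n=\lfloor t^{-1/b}\rfloor$, where $b$ is large and depends only on $r$.

Finally, scaling the generating function of $E$ shows that $\Delta^{-1}E\Delta$ is generated by a time-dependent Hamiltonian $K_\sigma$ with $\|K_\sigma\|_{r+1}=O(n^{C_r-p})$. Let $\Gamma$ be the time-one map of $t\chi(\theta)K_\sigma(\theta/t,s)$, where $\chi$ passes from $0$ to $1$ in an interval placed before all the others. Then $\Gamma R_t\Gamma^{-1}$ is a plug for $\Delta^{-1}E\Delta$. Its size is $O(t+n^{C_r'-p})$, with $C_r'$ independent of $p$. We take $p>C'_r$ and concatenate.
\end{proof}

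\subsection{The Start-up Flow on a Non-spherical Surface}

Let $\cM$ be non-spherical. By the classification of surfaces, it has an open subset of full measure diffeomorphic to a torus or a Klein bottle with $\ell$ punctures. Write this torus or Klein bottle as $(\RR\times\TT)/(\theta+1,s)\sim(\theta,\pm s)$.

Divide $(0,1)$ in the first case, and $(0,\frac12)$ in the second, into equal intervals $J_1,\dots,J_\ell$ with midpoints $s_i$. Put the punctures at $(\frac78,s_i)$, and use polar coordinates $(\varrho,\phi)$ around them. As in Section \ref{startup}, extend the coordinate $b=\varrho^2/2$ down to $b>-1$, with area form $db\,d\phi$. By (T2), identify the resulting surface $\cN$ with a subset of full measure of $\cM$.

Let $k=\sum\delta_ik_i$, where the $k_i(b)$ are convex and nondecreasing and vanish exactly for $b\le-1+1/i$. By (T3) we can make $k(b)\sin\phi$ extend smoothly by zero across the frontier of $\cN$. Fix a small $\varrho_1$, less than $1/8$ and $|J_i|/4$. By convex interpolation, choose $\kappa$ equal to $k^2/2$ near $b=-1$ and to $b$ for $b\ge\varrho_1^2/2$, with $\kappa''>0$ in between.

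The relation $\varrho^2/2=\kappa(b)$ identifies $\cN$ with the punctured surface. It turns the area into $\rho\,d\theta\,ds$, where $\rho=1/\kappa'$ is a decreasing function of $\varrho$ that equals $1$ for $\varrho\ge\varrho_1$. The field $X=\rho^{-1}\p_\theta$ is divergence free. Near the ends its Hamiltonian is $\pm k(b)\sin\phi$. So it extends smoothly to $\cM$ and vanishes to infinite order outside $\cN$.

For $s\ne s_1,\dots,s_\ell$, the return time to $\{\theta=0\}$ is $1+\tau_1(s)$. The function $\tau_1$ is supported where $\sigma=|s-s_i|\le\varrho_1$ for some $i$, and there $\tau_1'$ has the sign of $s_i-s$. Moreover
\[
|\tau_1'(s)|=2\int_\sigma^{\varrho_1}\frac{\sigma|\rho'(\varrho)|}{\sqrt{\varrho^2-\sigma^2}}\,d\varrho\ \ge\ \frac{2\sigma(\rho(\sigma)-1)}{\varrho_1}.
\]
As $\sigma\to0$ we have $\sigma\rho(\sigma)=1/k'\to\infty$. Hence
\begin{equation}\label{twist}
|\tau_1'|\ge c_0>0\qquad\text{for }0<|s-s_i|\le\varrho_1/2 .
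\end{equation}

\subsection{A Hyperbolic Map that Absorbs the Twist}

Put $\mathrm{Tw}_t(x,s)=(x-\tau_1(s)/t,\,s)$.

\begin{lem}\label{model}
For each $i$ there is an area preserving diffeomorphism $P_i$ of $\TT\times\overline{J_i}$ with the following properties. It is infinitely tangent to the identity at the boundary, and isotopic to the identity relative to the boundary. Off two fixed points, the open annulus carries a continuous cone field which, for all small $t$, is invariant under $\mathrm{Tw}_t\circ P_i$ wherever this map is defined, and strictly invariant almost everywhere.
\end{lem}

\begin{proof}
As in \cite{K}, we work on the four-punctured sphere $\Sigma=(\TT^2\setminus\{0,\frac12\}^2)/\pm\id$, with coordinates $(x,y)$. By (T2), there is a diffeomorphism $\Upsilon$ from $\Sigma$ onto $\TT\times J_i$ minus two points which multiplies area by a constant and satisfies
\[
\Upsilon(x,y)=\big(x,\ s_i+2|J_i|(y-\tfrac14)\big)\qquad\text{for }|y-\tfrac14|\le\tfrac18 .
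\]

Let $V(x,y)=(x,y+2x)$ and $H_\alpha(x,y)=(x+\alpha(y),y)$, where $\alpha:\TT\to\TT$ is odd and $\alpha(0)=\alpha(\frac12)=0$. We require that $\alpha'\le0$ on $[0,\frac14]$ and $\alpha'\ge0$ on $[\frac14,\frac12]$. We also require $|\alpha'|=2$ near $0$ and $\frac12$, and $|\alpha'|\ge2$ on $[0,\frac12]$ outside the interval corresponding to $|s-s_i|<\varrho_1/2$.

Through $\Upsilon$, composing with $\mathrm{Tw}_t$ replaces $\alpha$ by an odd function $\beta$ which is singular at $\pm\frac14$. The derivatives $\beta'-\alpha'$ and $\alpha'$ have the same sign. So by \eqref{twist}, $|\beta'|\ge2$ off $\pm\frac14$ when $t$ is small. The matrix
\[
D(VH_\beta V)=\begin{pmatrix}1+2\beta'&\beta'\\4+4\beta'&1+2\beta'\end{pmatrix}
\]
has determinant one, and its entries are nonzero and of one sign. It therefore strictly increases the quadratic form $q=dx\,dy$ on nonzero vectors.

It remains to slow the map down at the punctures. Near each of them, $VH_\beta V=VH_\alpha V=\pm M$, where $M$ is the time-one map of a Hamiltonian $c_1y^2-c_2x^2$ with $c_1,c_2>0$. Let $\psi$ be even and convex, with $\psi''>0$ off $0$ and $\psi(y)=y^2$ for $|y|\ge\delta$. Near $0$ we take $\psi=\sum\delta_n\psi_n$, where each $\psi_n$ is even, convex and zero near $0$. Put $e(y)=y^2-\psi(y)$, so that $|e|\le\delta^2$. Let $\chi$ be a fixed even cut-off function with small support, equal to $1$ near $0$. Define
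\[
\cH=c_1\big(y^2-e(y)\chi(x)\big)-c_2\big(x^2-e(x)\chi(y)\big).
\]
Then
\[
\cH_{yy}=c_1\big(2(1-\chi(x))+\chi(x)\psi''(y)\big)+c_2\,e(x)\chi''(y).
\]
For small $\delta$, the last term is nonzero only where the first equals $2c_1$, and it is $O(\delta^2)$. So $\cH_{yy}\ge0$, with strict inequality for $y\ne0$. Likewise $\cH_{xx}\le0$, with strict inequality for $x\ne0$. Along the flow of $\cH$ we have $\dot q=\cH_{yy}\,dy^2-\cH_{xx}\,dx^2$.

Let $\widetilde M$ be the time-one map of $\cH$. Let $\Theta$ equal $M^{-1}\widetilde M$ near each puncture and the identity elsewhere. Then $VH_\beta V\Theta$ never decreases $q$, and increases it strictly almost everywhere. Put
\[
P_i=\Upsilon\,H_\alpha V\Theta V\,\Upsilon^{-1}.
\]
The map $\mathrm{Tw}_t\circ P_i$ is conjugate to $VH_\beta V\Theta$ by $V\Upsilon^{-1}$. The pull-back of $\{q\ge0\}$ is the required cone field.

Near each end, $P_i$ is the time-one map of the Hamiltonian $c_1\psi(y)-c_2\psi(x)$, transported by $\Upsilon V^{-1}$. By (T3), we can choose the $\delta_n$ so that $P_i$ extends smoothly to the closed annulus, infinitely tangent to the identity at the added points.

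Finally, we may increase $|\alpha'|$ on either side of $\frac14$, within $|y-\frac14|<\frac18$, by a bump of integer mass. This composes $P_i$ with any desired power of the Dehn twist and preserves all our requirements. So we can make $P_i$ isotopic to the identity relative to the boundary.
\end{proof}

\subsection{Proof of Theorem \ref{B}(2)}

We use the cone criterion of Katok and Burns \cite{KB} in dimension two; see also \cite{W,BG}.

\begin{thm}\label{cones}
Let $f$ be an area preserving diffeomorphism of a closed oriented surface. Let $U$ be a connected open set with $f(U)\cap U\ne\emptyset$, carrying a continuous cone field. Suppose that $Df^n$ maps the cone at $z$ into the cone at $f^nz$ whenever $n>0$ and $z,f^nz\in U$. Suppose also that for almost every $z\in U$ the inclusion is strict for some $n$. Then, on $\bigcup_{n\in\ZZ}f^nU$, the map $f$ is Bernoulli and has nonzero exponents almost everywhere.
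\end{thm}

Let $P:\TT^2\to\TT^2$ equal $P_i$ on $\TT\times J_i$ and the identity elsewhere. It preserves area, is isotopic to the identity, and fixes the circle $s=0$. A translation in $x$ therefore cancels its flux, and $P=R_cP'$ with $P'$ Hamiltonian \cite{MS}.

Choose a small $t$ with $-1/t\equiv c\pmod1$. Let $f$ be the time-$t$ map of $X$, with the plug of Lemma \ref{torusplug} inserted over $\frac14<\theta<\frac12$. Then $f$ preserves area, and $\|f-\id\|_r<\ve$ if $t$ is small.

In the coordinates $(x,s)=(\theta/t,s)\in\TT^2$, the first return map to $\{0\le\theta<t\}$ is $\Delta^{-1}P'\Delta$ followed by
\[
(x,s)\mapsto\big(x-(1+\tau_1(s))/t,\ \pm s\big).
\]
The map $\Delta$ commutes with $R_c$ and $\mathrm{Tw}_t$. So the return map is $\Delta^{-1}\mathrm{Tw}_tP\Delta$, followed by $s\mapsto-s$ in the case of the Klein bottle. In that case $\mathrm{Tw}_tP$ is the identity for $-\frac12<s<0$. In both cases, the first return to $\TT\times J_i$ is therefore $\Delta^{-1}\mathrm{Tw}_tP_i\Delta$.

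Let $U_i$ be the set $\{0<\theta<3t,\ s\in J_i\}$ with the finitely many copies of the two exceptional points removed. Give it the cone field of Lemma \ref{model}, pulled back by $\Delta$ and extended periodically in $x$. The hypotheses of Theorem \ref{cones} hold for $U_i$, after passing to the double and the orientation cover of $\cM$ if necessary.

The open sets $\bigcup_nf^nU_i$, $1\le i\le\ell$, are disjoint. They cover $\cM$ mod $0$, because almost every orbit meets $\{0\le\theta<t\}$. Thus $f$ is nonuniformly hyperbolic and has exactly $\ell$ ergodic components, each open and Bernoulli. \qed

\end{document}
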